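\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Arf}{Arf}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}

\title[Four-manifolds with fundamental group $\ZZ^2$]{Hermitian forms and four-manifolds with fundamental group $\ZZ^2$}
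\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study two classification problems attached to the group $\ZZ^2$. First, we show that an indefinite nonsingular Hermitian form of rank at least three over $\ZZ[\ZZ^2]$ is determined by its rank, signature, parity and Arf invariant. The least rank of a form with nonzero Arf invariant is two, which answers for this group a question of Hambleton--Kreck--Teichner. Second, we classify closed oriented smooth four-manifolds with fundamental group $\ZZ^2$ up to homeomorphism by numerical invariants, except when the Euler characteristic is two and the signature is zero. Both classifications rest on an analogue of Eichler's criterion over $\ZZ[\ZZ^2]$.
\end{abstract}

\maketitle

\section{Introduction}

The homeomorphism type of a closed, simply connected, smooth four-manifold depends only on its Euler characteristic, its signature and whether it is spin. Three theorems enter this statement. Freedman's theorem reduces the problem to the intersection form, Donaldson's theorem identifies the definite forms that occur, and indefinite unimodular lattices are classified by rank, signature and parity; see \cite{FQ90}.

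The first step is also available for the fundamental group $\ZZ^2$. Extending work of Hillman, Hambleton--Kreck--Teichner \cite{HKT09} reduced the homeomorphism problem for solvable Baumslag--Solitar groups, among them $\ZZ^2$, to the isometry problem for nonsingular Hermitian forms over the group ring. In \cite[Remark~1.1]{HKT09} they describe the latter as a difficult algebraic problem. They also note that the least rank of a form with nonzero Arf invariant is unknown.

Two questions therefore remain:
\begin{enumerate}[label=\textup{(\Roman*)}]
\item What are the indefinite nonsingular Hermitian forms over $\ZZ[\ZZ^2]$, and in which rank does the Arf invariant first appear?
\item Do numerical invariants determine a smooth four-manifold with fundamental group $\ZZ^2$ up to homeomorphism?
\end{enumerate}
We answer both, with one exception: we do not classify the indefinite forms of rank two, or the manifolds that carry them.

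\subsection{Classification of indefinite forms}

Let $\Lambda=\ZZ[s^{\pm1},t^{\pm1}]$, with the involution $\bar s=s^{-1}$, $\bar t=t^{-1}$. A \emph{form} is a nonsingular Hermitian form on a free $\Lambda$-module of finite rank. Setting $s=t=1$ in a form $\lambda$ gives a unimodular lattice $\lambda_\ZZ$, and the words signature, even, odd and definite refer to this lattice. An even form has an invariant $\Arf(\lambda)\in\ZZ/2$, which vanishes exactly when $\lambda$ is stably extended from $\ZZ$.

We write $\langle\pm1\rangle$, $H$ and $E_8$ for the forms extended from the usual lattices, where $H$ is the hyperbolic plane. For $m<0$, the symbol $mE_8$ means $|m|$ copies of $-E_8$. Put
\begin{equation}\label{eq:theta}
\Theta=\begin{pmatrix}\beta+\beta^2&1+\beta(1-s)\\ 1+\beta(1-s^{-1})&2-s-s^{-1}\end{pmatrix},
\qquad \beta=2-t-t^{-1}.
\end{equation}

\begin{theorem}\label{thm:forms}
The matrix $\Theta$ defines an even form with $\Arf(\Theta)=1$. Every indefinite form of rank at least three is isometric to exactly one of
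\[
k\langle1\rangle\perp l\langle-1\rangle,\qquad kH\perp mE_8,\qquad \Theta\perp(k-1)H\perp mE_8,
\]
where $k,l\geq1$ and $m\in\ZZ$.
\end{theorem}

Even forms have even rank, so two is the least rank of a form with nonzero Arf invariant.

The classification up to adding hyperbolic planes is known, and the difficulty lies in cancelling them. Over the three-dimensional ring $\Lambda$, Bass's cancellation theorem \cite[Chapter~IV, \S3]{Bas73} requires that four hyperbolic planes remain. For the ring in one variable, Hambleton--Teichner \cite{HT97} showed that a form is extended from $\ZZ$ when both of its indices of inertia are at least three. We show that over $\Lambda$ a single hyperbolic plane suffices, provided its complement is nonzero (Corollary~\ref{cor:cancel}).

Our argument does not reach the following case.

\begin{question}\label{q:two}
Is every indefinite form of rank two isometric to $\langle1\rangle\perp\langle-1\rangle$, $H$ or $\Theta$?
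\end{question}

\subsection{Homeomorphism classification of four-manifolds}

Let $M$ be a four-manifold with $\pi_1(M)=\ZZ^2$. It has \emph{type I} if its universal cover is not spin, \emph{type II} if $M$ is spin, and \emph{type III} otherwise. The equivariant intersection form on $\pi_2(M)$, divided by its radical, is a form $\lambda_M$ of rank $\chi(M)$ and signature $\sigma(M)$. It is odd exactly in type~I. We set $\Arf(M)=\Arf(\lambda_M)$ in types II and III, and $\Arf(M)=0$ in type~I.

\begin{theorem}\label{thm:manifolds}
Consider the four-manifolds with fundamental group $\ZZ^2$ and $(\chi,\sigma)\neq(2,0)$ that are smoothable or satisfy $\chi>|\sigma|$. Two of them are homeomorphic if and only if they have the same Euler characteristic, signature, type, Kirby--Siebenmann invariant and Arf invariant. In particular, the smooth ones of type~I are homeomorphic to
\[
(T^2\times S^2)\,\#\,k\,\CP^2\,\#\,l\,\overline{\CP}{}^2,\qquad k+l=\chi,\quad k-l=\sigma.
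\]
\end{theorem}

An almost complex four-manifold has $\chi+\sigma\equiv0\pmod4$. The theorem therefore covers every compact complex surface and every closed symplectic four-manifold with this fundamental group.

Two manifolds are \emph{stably homeomorphic} if they become homeomorphic after connected sums with copies of $S^2\times S^2$. For them we obtain a statement without exceptions.

\begin{corollary}\label{cor:one}
Let $M$ and $M'$ be stably homeomorphic four-manifolds with fundamental group $\ZZ^2$ and $\chi(M)=\chi(M')$. Then
\[
M\,\#\,(S^2\times S^2)\cong M'\,\#\,(S^2\times S^2).
\]
In general the summand $S^2\times S^2$ cannot be omitted.
\end{corollary}

The same bound for finite groups is due to Hambleton--Kreck \cite{HK93}. For infinite groups, Crowley--Sixt \cite{CS11} and Khan \cite{Kha17} gave bounds that grow with the Hirsch length. For example, \cite[Corollary~2.4]{Kha17} gives four summands for $\ZZ^2$.

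\subsection{Idea of the proof}
\begin{itemize}
\item Eichler's criterion \cite{Eic52} describes the orbits of primitive vectors in a lattice containing two hyperbolic planes. Theorem~\ref{thm:eichler} is an analogue for isotropic vectors over $\Lambda$. We move a given vector until one coordinate $b$ is comaximal with $\bar b$. Modulo such a $b$, the unitary group induces every elementary matrix, and Vaserstein's theorem on unimodular rows applies. To find $b$, we take imaginary parts of four coordinates. This gives a row of length four over the fixed ring of the involution, on which unitary transformations act symplectically, and Vaserstein's theorem applies again.

Imaginary parts have denominators. We therefore treat the vector first at $s,t=\pm1$, then modulo $s^2-1$, and finally over $\Lambda$. Theorem~\ref{thm:forms} follows once each stable class has a representative with a hyperbolic summand. For this we use $\Theta$.

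\item For Theorem~\ref{thm:manifolds}, it remains to diagonalize the definite form of a smooth manifold. A fibre of $M\to T^2$ lifts to every finite cover. This bounds the defect of characteristic vectors in all covers at once, whereas a positive defect would grow with the degree.
\end{itemize}

\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects notation and the results quoted from algebra and surgery. Section~\ref{sec:eichler} proves the orbit criterion. Section~\ref{sec:arf} constructs $\Theta$ and proves Theorem~\ref{thm:forms}. Section~\ref{sec:manifolds} treats definite forms and proves Theorem~\ref{thm:manifolds} and Corollary~\ref{cor:one}.

\subsection*{Attribution and disclosure of AI use}
The comparison of linear and symplectic orbits in Lemma~\ref{lem:symplectic} goes back to Vaserstein \cite[Lemma~5.5]{SV76}, and the double ring used there is a standard device. The form $\Theta$ is extracted from the product formula of Clauwens, as made explicit by Mio--Ranicki \cite{MR06}. Testing a definite equivariant form by short characteristic vectors in finite covers is an idea of Friedl--Hambleton--Melvin--Teichner \cite{FHMT07}. This paper was written by an AI language model.

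\subsection*{Conventions}
Rings are commutative, and forms are linear in the first variable. Unless stated otherwise, manifolds are topological, closed, connected and oriented, and homeomorphisms preserve orientation.

\section{Preliminaries}\label{sec:prelim}

This section introduces the isometries used throughout, proves a lemma on symplectic orbits, and recalls the stable classification.

\subsection{Eichler transformations}

Write $\Tr x=x+\bar x$ and $|x|^2=x\bar x$. Let $R\subset\Lambda$ be the fixed ring of the involution. It is finitely generated of dimension three, and $\Lambda$ is a finite $R$-module. Put
\[
\fm=(2,s-1,t-1),\qquad \fd=(s^2-1,t^2-1).
\]
Comparing coefficients shows that an element of $R$ is a trace if and only if it lies in $\fm$. The ideal $\fd$ is the common kernel of the four \emph{characters} $\phi\colon\Lambda\to\ZZ$ given by $s,t\mapsto\pm1$. Finitely generated projective $\Lambda$-modules are free \cite{Swa78}, so an orthogonal summand of a form is a form.

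A vector $u$ is \emph{even} if $(u,u)\in\fm$, and \emph{unimodular} if its coordinates generate the unit ideal. A \emph{hyperbolic pair} consists of isotropic vectors $e,f$ with $(e,f)=1$. In an even form, every unimodular isotropic vector $e$ belongs to a hyperbolic pair: if $(e,w)=1$ and $(w,w)=\Tr c$, take $f=w-ce$.

Let $y$ be isotropic, let $(u,y)=0$, and suppose $\Tr c=(u,u)$. The \emph{Eichler transformation}
\[
E(y,u,c)\colon x\longmapsto x+(x,y)u-(x,u)y-c\,(x,y)y
\]
is an isometry, with inverse $E(y,-u,\bar c)$. Suppose $L=H\perp N$, with $H$ spanned by a hyperbolic pair $e,f$, and write $(a,b,z)$ for $ae+bf+z$. For $u\in N$ we have
\begin{align}
E(e,u,c)(a,b,z)&=\bigl(a-(z,u)-cb,\ b,\ z+bu\bigr),\label{eq:Ee}\\
E(f,u,c)(a,b,z)&=\bigl(a,\ b-(z,u)-ca,\ z+au\bigr).\label{eq:Ef}
\end{align}
The vector $(a,b,z)$ is isotropic if and only if
\begin{equation}\label{eq:isotropic}
\Tr(a\bar b)+(z,z)=0.
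\end{equation}

\subsection{Unimodular rows}

Our main arithmetic input is due to Vaserstein \cite[Corollary~18.1 and Theorem~18.2]{SV76}. For $n\geq\dim A+2$ it is Bass's stable range theorem.

\begin{theorem}\label{thm:vaserstein}
Let $A$ be a finitely generated $\ZZ$-algebra, and let $n\geq\max(3,\dim A+1)$. Then the elementary group $E_n(A)$ is transitive on the unimodular vectors of $A^n$.
\end{theorem}

Let $\Sp_4$ be the group preserving $\langle x,y\rangle=x^{\mathsf T}\Omega y$, where $\Omega=\left(\begin{smallmatrix}0&1_2\\-1_2&0\end{smallmatrix}\right)$, and put $\mathbf e=(1,0,0,0)^{\mathsf T}$.

\begin{lemma}\label{lem:symplectic}
Let $A_0$ be a quotient of $R$ and let $\rho\in R$. If $p\in A_0^4$ is unimodular and $p\equiv\mathbf e\pmod{\rho A_0}$, there is $g\in\Sp_4(R)$ with $g\equiv1\pmod{\rho R}$ and $gp=\mathbf e$.
\end{lemma}
\begin{proof}
For any ring $D$, let $\mathcal T(D)\subset\Sp_4(D)$ be generated by the transvections $x\mapsto x+\langle x,w\rangle w$. We claim that each $E_4(D)$-orbit of unimodular vectors lies in one $\mathcal T(D)$-orbit.

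If $\langle x,y\rangle=1$, the transvection with $w=y-x$ sends $x$ to $y$. Hence two vectors on which the same linear functional takes the value $1$ are $\mathcal T(D)$-equivalent. Now let $\mu^{\mathsf T}x=1$, let $r\in D$, and choose distinct indices $i,j,k$. In terms of matrix units, the alternating matrices
\[
X=r(E_{ik}-E_{ki}),\qquad Y=E_{kj}-E_{jk}
\]
satisfy $XY=rE_{ij}$ and $XYX=0$. Set
\[
x_1=x-X\mu,\qquad \mu_1=\mu+Yx_1,\qquad x_2=x_1+X\mu_1=(1+rE_{ij})x.
\]
Then $\mu^{\mathsf T}x=\mu^{\mathsf T}x_1=\mu_1^{\mathsf T}x_1=\mu_1^{\mathsf T}x_2=1$, which proves the claim.

Take $D=\{(x,y)\in A_0\times A_0:x-y\in\rho A_0\}$. This ring is finite over $A_0$, so it is finitely generated of dimension at most three. The vector $(p,\mathbf e)\in D^4$ is unimodular, because it is so over the integral extension $A_0\times A_0$. By Theorem~\ref{thm:vaserstein} and the claim, an element of $\mathcal T(D)$ sends it to $(\mathbf e,\mathbf e)$. The analogous double of $R$ maps onto $D$, and transvections lift. We obtain $g_1,g_2\in\Sp_4(R)$, congruent modulo $\rho$, with $g_1p=g_2\mathbf e=\mathbf e$ in $A_0^4$. Take $g=g_2^{-1}g_1$.
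\end{proof}

\subsection{Four-manifolds and stable isometry}

We use the following statements from \cite[Theorems~A and~B, Lemma~4.1]{HKT09}.

\begin{theorem}\label{thm:HKT}
Consider four-manifolds with fundamental group $\ZZ^2$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The form $\lambda_M$, the type and the Kirby--Siebenmann invariant determine $M$ up to homeomorphism.
\item Every form occurs as $\lambda_M$. An odd form occurs with either Kirby--Siebenmann invariant.
\item Manifolds of type~I with equal signatures and equal Kirby--Siebenmann invariants are stably homeomorphic.
\end{enumerate}
\end{theorem}

For a form $\lambda$ and $j\geq1$, put $\lambda(j)=\lambda/(s^j-1,t^j-1)\lambda$. The coefficient of the identity in $(x,y)\in\ZZ[(\ZZ/j)^2]$ makes this a unimodular lattice of rank $j^2\rk\lambda$, and $\lambda(1)=\lambda_\ZZ$.

Let $M_j\to M$ be the cover with group $j\ZZ^2$. Let $F_j\in H_2(M_j)$ be dual to the pullback of the generator of $H^2(T^2)$ under the classifying map. Then $F_j^2=0$. By Hopf's exact sequence, $F_j$ is primitive and the Hurewicz map has image $F_j^\perp$. This map respects intersection numbers, so dividing by radicals gives
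\begin{equation}\label{eq:homology}
\lambda_M(j)\cong F_j^\perp/\ZZ F_j.
\end{equation}
In particular, $\lambda_M$ has rank $b_2(M)-2=\chi(M)$ and signature $\sigma(M)$.

Every $x\in\Lambda$ with $\bar x=-x$ is of the form $c-\bar c$. An even form therefore has a unique quadratic refinement, and defines a class in Wall's group $L_4(\Lambda)$. The splitting theorem of Shaneson and Wall (see \cite[\S5]{MR06}) gives
\begin{equation}\label{eq:shaneson}
L_4(\Lambda)=L_4(\ZZ)\oplus L_2(\ZZ)=\ZZ\oplus\ZZ/2.
\end{equation}
The first summand is generated by $E_8$, and the second by the product of the Kervaire form with $T^2$. The second coordinate of $\lambda$ is $\Arf(\lambda)$. Automorphisms of $\ZZ^2$ preserve it, since they fix extended forms.

\begin{lemma}\label{lem:stable}
Let $\lambda,\lambda'$ have the same rank, signature and parity, and the same Arf invariant if they are even. Then $\lambda\perp rH\cong\lambda'\perp rH$ for some $r$.
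\end{lemma}
\begin{proof}
For even forms this is \eqref{eq:shaneson}. If $\lambda$ is odd, realize it by a manifold with zero Kirby--Siebenmann invariant. By Theorem~\ref{thm:HKT}(3), this manifold is stably homeomorphic to the manifold $(T^2\times S^2)\#k\CP^2\#l\overline{\CP}{}^2$ with the same $\chi$ and $\sigma$. Thus $\lambda$, and likewise $\lambda'$, is stably isometric to $k\langle1\rangle\perp l\langle-1\rangle$.
\end{proof}

\section{An Eichler criterion over $\Lambda$}\label{sec:eichler}

Throughout this section, $N_0$ is a form of positive rank, and
\[
N=H\perp N_0,\qquad L=H\perp N.
\]
Let $e,f$ and $e',f'$ be the hyperbolic pairs of the first summands of $L$ and $N$. Let $v\in L$ be a member of some hyperbolic pair, and write
\[
v=(a,b,z),\qquad z=a'e'+b'f'+z_0,\qquad z_0\in N_0.
\]
We will move $v$ to $f$ by isometries of $L$. After each isometry we keep the same letters for the new vector and its coordinates.

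\subsection{Comaximal coordinates}

\begin{definition}
Let $I=\bar I$ be an ideal of $\Lambda$. The vector $v$ is \emph{standard modulo $I$} if some isometry of $L$ sends it into $f+IL$.
\end{definition}

\begin{lemma}\label{lem:unit}
If $a'\equiv1$ modulo $I+(b)$, then $v$ is standard modulo $I$. This holds in particular if $b$ is a unit modulo $I$.
\end{lemma}
\begin{proof}
The isometry $E(e,\mu e',0)$ replaces $a'$ by $a'+\mu b$, so we can arrange $a'\equiv1\pmod I$. Next, $E(f,\nu f',0)$ replaces $b$ by $b-\bar\nu a'$, so we can arrange $b\equiv1\pmod I$. By \eqref{eq:isotropic}, the isometry $E(e,-z,-\bar ab)$ is defined. It sends $v$ to
\[
\bigl(a-\Tr(a\bar b)+\bar ab^2,\ b,\ z-bz\bigr)\equiv(0,1,0).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:split}
Suppose $I\subset\fm$ and $I+(b,\bar b)=\Lambda$. Then $v$ is standard modulo $I$.
\end{lemma}
\begin{proof}
The hypotheses give $b\notin\fm$. Hence $B=\Lambda/(I+(b))$ has dimension at most two, and $\tau=1-|b|^2$ equals $\Tr\theta$ for some $\theta\in\Lambda$. In $B$ we have $\tau=1$, and $\bar b$ is a unit.

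The vector $z$ is unimodular over $B$. Indeed, if its coordinates lay in a maximal ideal of $B$, then so would $a\bar b$ by \eqref{eq:isotropic}. All coordinates of $v$ would then lie in that ideal, which is impossible.

For $y\in\{e',f'\}$ and $u\in N_0$, put $c=|b|^2\tau\theta\,(u,u)$. The isometries $E(y,\bar b\tau u,c)$ and $E(y,-b\tau u,c)$ of $N$ act on $N\otimes B$ by
\[
x\longmapsto x+\bar b\,(x,y)u,\qquad x\longmapsto x+\bar b\,(x,u)y.
\]
Complete $e',f'$ to a basis of $N$ by a basis of $N_0$. Since $N_0$ is nonsingular, these maps include all elementary matrices over $B$ with exactly one index in $\{1,2\}$. Since $N_0\neq0$, commutators give the others. By Theorem~\ref{thm:vaserstein}, an isometry of $N$ makes $z=e'$ in $N\otimes B$. It does not change $b$, so Lemma~\ref{lem:unit} applies.
\end{proof}

\subsection{The four characters}

The involution is trivial modulo $\fd$, so there we need a separate argument. It is a Euclidean algorithm at level four.

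\begin{proposition}\label{prop:characters}
The vector $v$ is standard modulo $\fd$.
\end{proposition}
\begin{proof}
We first arrange $b\notin\fm$. If $b\in\fm$ and $a\notin\fm$, exchange $e$ and $f$. Suppose $a,b\in\fm$, and let $z^*$ be the $N$-component of a hyperbolic partner of $v$. Then $z^*$ is even by \eqref{eq:isotropic}, and $(z,z^*)\equiv1\pmod\fm$. So an isometry $E(f,z^*,c)$ gives $b\notin\fm$. By Lemma~\ref{lem:unit}, we may now assume $v\equiv f\pmod{\fm^2}$. For each character $\phi$, the image $v_\phi$ of $v$ in the unimodular lattice $L_\phi=L\otimes_\phi\ZZ$ is then congruent to $f$ modulo $4$.

Fix $\phi$, and let $G$ be the image of the isometry group of $L$ in $\mathrm O(L_\phi)$. Let $G'$ be the image of those isometries that are trivial at the other three characters and trivial modulo $4$ at $\phi$. It is normal in $G$. It suffices to prove $f\in G'v_\phi$, since we can then treat the characters one at a time.

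Over $\ZZ$ the parameter $c$ of an Eichler transformation is determined by $u$, and we omit it. Even vectors $u\in N_\phi$ lift to even vectors of $N$, so $E(e,u)$ and $E(f,u)$ lie in $G$. The element $(1+\phi(s)s)(1+\phi(t)t)\in\fm$ has value $4$ at $\phi$ and $0$ at the other characters. Multiplying lifts by it shows that
\[
E(e,4u),\ E(f,4u)\in G'\qquad\text{for all }u\in N_\phi.
\]

Choose $(a,b,z)\in G'v_\phi$ with $b$ of least absolute value. Let $y\in N_\phi$ be primitive and isotropic, choose $w\in N_\phi$ with $(w,y)=1$, and put $d=(z,y)$. By \eqref{eq:Ee} and \eqref{eq:Ef}, the elements $E(f,-y)$ and $E(e,2w)$ of $G$ act on the column $(b,d)^{\mathsf T}$ by
\[
P=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad Q=\begin{pmatrix}1&0\\2&1\end{pmatrix}.
\]
These matrices generate $\Gamma_0(2)$. The group $\Gamma(4)$ is torsion-free of genus zero, so it is generated by its cusp stabilizers. Every cusp is $\Gamma_0(2)$-equivalent to $\infty$ or $0$. Hence $\Gamma(4)$ is the normal closure of $P^4$ and $Q^2$ in $\Gamma_0(2)$, and each of its elements is induced by an element of $G'$.

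Let $m=\pm\gcd(b,d)$, with the sign for which $m\equiv1\pmod4$. The coprime pair $(b/m,d/m)$ is congruent to $(1,0)$ modulo $4$, so a matrix in $\Gamma(4)$ sends $(b,d)$ to $(m,0)$. Minimality gives $b\mid(z,y)$.

The primitive isotropic vectors $e'$, $f'$ and $e'+2u-2(u,u)f'$, for $u\in(N_0)_\phi$, span a lattice containing $2N_\phi$. Since $b$ is odd and $z\in4N_\phi$, it follows that $z=4bu$ for some $u\in N_\phi$. Applying $E(e,-4u)$ gives $z=0$, and then $a=0$ by \eqref{eq:isotropic}. The resulting vector is primitive and $b\equiv1\pmod 4$, so it equals $f$.
\end{proof}

\subsection{Imaginary parts}

The next proposition removes the two generators of $\fd$ in turn.

\begin{proposition}\label{prop:extension}
Let $(I,\gamma)$ be $((s^2-1),t)$ or $(0,s)$, and put $\delta=\gamma-\bar\gamma$. If $v$ is standard modulo $I+(\delta)$, then it is standard modulo $I$.
\end{proposition}
\begin{proof}
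Put $A=\Lambda/I$ and $\rho=\delta^2=\Tr(\gamma\delta)$. All isometries below are defined over $\Lambda$, but coordinates are read in $A$. By Lemma~\ref{lem:unit}, the vector $v$ is standard modulo $I+(\rho^2)$. Multiplication by $\gamma$ is an isometry, so we may assume
\begin{equation}\label{eq:congruence}
v\equiv\gamma f\pmod{\rho^2}.
\end{equation}
The element $\delta$ is not a zero divisor in $A$. When $x-\bar x\in\delta A$, write $\im x=(x-\bar x)/\delta$. Put $(u_1,u_2,u_3,u_4)=(e,e',\delta f,\delta f')$, and define
\[
p=\bigl(\im(v,u_i)\bigr)_{1\leq i\leq4}=(\im b,\ \im b',\ -\Tr a,\ -\Tr a')^{\mathsf T}.
\]
Let $A_0$ be the image of $R$ in $A$. Since $\im(\rho^2x)=\rho\Tr(\delta x)$, condition \eqref{eq:congruence} gives $p\in A_0^4$ and $p\equiv\mathbf e\pmod{\rho A_0}$.

The first three steps make $p$ unimodular and preserve \eqref{eq:congruence}. For $y\in\{e,f\}$ and $u=\rho^2w$ with $w\in N$, we abbreviate
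\[
E(y,u)=E\bigl(y,u,\gamma\delta\rho^3(w,w)\bigr).
\]
This isometry is the identity modulo $\rho^2$. By a \emph{residue algebra} we mean $K=A/(\fp\cap\bar\fp)$, where $\fp$ is maximal and $\delta\notin\fp$. It is a quadratic \'etale algebra over its fixed field, and both $\Tr$ and $\im$ map onto that field. By the Chinese remainder theorem, $u$ can be prescribed in any finite set of residue algebras.

We will also use the following way of lowering dimension. If a function is nonzero at a chosen closed point of each irreducible component of a locally closed subset of $\Spec A$, then its zero set in that subset has smaller dimension.

\smallskip\noindent\emph{Step 1: we make $(b,z)$ nonzero in every residue algebra.}
The isometry $E(f,u)$ fixes $a$ and replaces $z$ by $z+au$. We have $\dim A\leq3\leq\rk N$. Choosing three coordinates of $u$ in succession, we arrange that $z$ has only finitely many zeros on the open set $a\rho\neq0$. There are then only finitely many residue algebras with $z=0$ and $a\neq0$. Choose $x\in\Lambda$ equal to $1$ in those of them where $b=0$, and to $0$ in the rest of them. The isometry $E(f,0,|x|^2\delta)$ replaces $b$ by $b-|x|^2\delta a$, which is nonzero in all of them. It fixes $f$, so it preserves \eqref{eq:congruence}. In a residue algebra with $z=0$ and $a=0$, we have $b\neq0$ because $v$ is unimodular.

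\smallskip\noindent\emph{Step 2: we make $\Tr a\equiv1$ modulo $(b,\bar b)$.}
Put $S=A/(b,\bar b)$. By \eqref{eq:congruence}, $\delta$ is a unit in $S$, and $\theta=\gamma/\delta$ has trace $1$. The ideal $J=(z,N)S$ is generated by the coordinates of $z$, so Step~1 gives $J+\bar J=S$. Write $1=x+\bar y$ with $x,y\in J$. Then $m=\theta x+\bar\theta y\in J$ has trace $1$. Choose $u\in\rho^2N$ such that $(z,u)=(\Tr a-1)m$ in $S$, and apply $E(e,u)$.

\smallskip\noindent\emph{Step 3: we make $p$ unimodular.}
Here we use only isometries $E(e,u)$ with $u\in\rho^2|b|^2N$. They fix $b$ and preserve the conclusion of Step~2. The closed set $V(p_1)\subset\Spec A$ has dimension at most two. On it $b=\bar b$ and $\rho$ is invertible. By Step~2, every common zero of the $p_i$ lies in
\[
\Sigma=V(p_1)\cap\{b\neq0\}.
\]
At finitely many residue algebras on $\Sigma$, the new vector $z+bu$ can be prescribed freely.

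Taking $u\in\Lambda f'$, we change $b'$ so that $\Sigma\cap V(p_2)$ has dimension at most one. Taking $u\in\Lambda e'$, we keep $b'$ and change $a'$ so that $Z=\Sigma\cap V(p_2,p_4)$ is finite. Finally we take $u\in N_0$, which fixes $p_1,p_2,p_4$. In a residue algebra $K$ on $Z$ we have $b=\bar b$, $b'=\bar b'$ and $\Tr a'=0$. Equation \eqref{eq:isotropic} thus becomes
\[
b\Tr a+(z_0,z_0)=0.
\]
The nonzero nonsingular form $N_0\otimes K$ has a vector that is not isotropic. Otherwise polarization would give $\Tr(\mu(x,y))=0$ for all $\mu,x,y$, although the trace pairing of $K$ is nondegenerate. Choose $u$ so that $z_0$ becomes such a vector in each $K$ on $Z$. Then $p_3$ has no zero on $Z$. Hence $p$ is unimodular over $A$. It is unimodular over $A_0$ as well, since $A$ is integral over $A_0$.

\smallskip\noindent\emph{Step 4: we make $\im b=1$.}
Lemma~\ref{lem:symplectic} gives $g\in\Sp_4(R)$ with $g\equiv1\pmod\rho$ and $gp=\mathbf e$. The Gram matrix of the $u_i$ is $-\delta\Omega$, and the involution fixes the entries of $g$. Therefore
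\[
h(u_i)=\sum_jg_{ij}u_j,\qquad h|_{N_0}=1
\]
defines an isometry of $L[1/\delta]$. Since $g^{\pm1}\equiv1\pmod{\delta^2}$, it preserves $L$ and is the identity modulo $\delta$. Moreover,
\[
(h^{-1}v,u_i)=\sum_jg_{ij}\,(v,u_j).
\]
Replacing $v$ by $h^{-1}v$ thus replaces $p$ by $gp=\mathbf e$. We now have $b-\bar b=\delta$ and $b\equiv\gamma\pmod\delta$ in $A$. So $(b,\bar b)$ contains the unit $\gamma$, and Lemma~\ref{lem:split} completes the proof.
\end{proof}

\subsection{The orbit criterion}

\begin{theorem}\label{thm:eichler}
Let $L=H\perp H\perp N_0$ with $N_0\neq0$. The isometry group of $L$ is transitive on the vectors that belong to a hyperbolic pair.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:characters}, such a vector is standard modulo $\fd=(s^2-1)+(t-\bar t)$. By Proposition~\ref{prop:extension}, it is standard modulo $(s^2-1)=(s-\bar s)$, and then modulo $0$.
\end{proof}

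\begin{corollary}\label{cor:cancel}
Let $N$ be a form of rank at least three that contains a hyperbolic pair. If $\lambda\perp rH\cong N\perp rH$ for some $r$, then $\lambda\cong N$.
\end{corollary}
\begin{proof}
By induction we may take $r=1$. Then $\lambda\cong v^\perp/\Lambda v$ for a member $v$ of a hyperbolic pair in $H\perp N$. Theorem~\ref{thm:eichler} gives $\lambda\cong f^\perp/\Lambda f\cong N$.
\end{proof}

\section{Forms with nonzero Arf invariant}\label{sec:arf}

To apply Corollary~\ref{cor:cancel}, we need models of every indefinite signature that contain a hyperbolic pair. Extended forms serve unless the Arf invariant is nonzero. This section constructs the remaining models.

\subsection{A form of rank two}

Put $\xi=1-s$ and $\eta=1-t$, so that $\beta=|\eta|^2$. We use the identities
\[
\Tr\xi=|\xi|^2,\qquad \bar s\xi=-\bar\xi,\qquad t\bar\eta=-\eta.
\]
By polarization, a form is determined by its length function $x\mapsto(x,x)$. The length function of \eqref{eq:theta} is
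\begin{equation}\label{eq:theta-length}
\Theta[x,w]=|\eta x|^2+|\beta x+\bar\xi w|^2+\Tr(\bar xw).
\end{equation}

\begin{proposition}\label{prop:theta}
The matrix $\Theta$ defines an even form of signature zero and Arf invariant one.
\end{proposition}
\begin{proof}
Let $\alpha$ and $\psi$ be the matrices
\[
\alpha=\begin{pmatrix}\xi&\xi\eta-1\\1&\eta\end{pmatrix},\qquad \psi=\begin{pmatrix}1&1\\0&1\end{pmatrix}.
\]
The matrix $\psi$ represents the Kervaire form in $L_2(\ZZ)$. By \cite[\S\S6--7]{MR06}, the matrix $\alpha$ is the almost symmetric form of $T^2$, and the product of $\psi$ with $T^2$ is the nonsingular quadratic form $\psi\otimes\alpha$. So the element of order two in \eqref{eq:shaneson} is represented by the even form $\Theta'$ on $\Lambda^2\oplus\Lambda^2$ with length function
\[
\Tr(x^*\alpha x+x^*\alpha y+y^*\alpha y).
\]
Here $\Tr(x^*\alpha x)=|\bar\xi x_1+\eta x_2|^2$. Since $\det\alpha=1$, we may use $w=\alpha y$ as coordinates. Then $y_2=\xi w_2-w_1$ and $y_1=w_2-\eta y_2$, and the length function becomes
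\[
|\bar\xi x_1+\eta x_2|^2+|t\bar\xi w_2-\bar s\eta w_1|^2+\Tr(\bar x_1w_1+\bar x_2w_2).
\]
Let $v$ be the unimodular vector with $x=(1,0)$ and $w=(-\xi,-\bar\eta)$. The middle term vanishes at $v$, so its length is $|\xi|^2-\Tr\xi=0$. Hence $\Theta'\cong H\perp v^\perp/\Lambda v$.

The pairing of $(x,w)$ with $v$ is $\xi x_1-s\eta x_2+w_1$. We can therefore identify $v^\perp/\Lambda v$ with the submodule given by $x_1=0$ and $w_1=s\eta x_2$. On it the length is
\[
|\eta x_2|^2+|t\bar\xi w_2-\eta^2x_2|^2+\Tr(\bar x_2w_2).
\]
As $\eta^2=-t\beta$, this is $\Theta[x_2,w_2]$.
\end{proof}

\begin{lemma}\label{lem:E8}
The form $\Theta\perp(-E_8)$ contains a hyperbolic pair.
\end{lemma}
\begin{proof}
The lattice $E_8$ contains $D_4=\{x\in\ZZ^4:\sum x_i\in2\ZZ\}$. The coordinates of
\[
u=(\eta,\ \beta+\bar\xi,\ \bar s,\ \bar t)
\]
have sum $4-2t$, so $u\in D_4\otimes\Lambda$. By \eqref{eq:theta-length}, the length of $u$ is $\Theta[1,1]$. Thus $((1,1),u)$ is a unimodular isotropic vector of the even form $\Theta\perp(-E_8)$.
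\end{proof}

\subsection{Proof of Theorem~\ref{thm:forms}}

The first assertion is Proposition~\ref{prop:theta}. The listed forms realize each possible set of invariants of an indefinite form exactly once. By Lemma~\ref{lem:stable} and Corollary~\ref{cor:cancel}, it suffices to realize each such set, in rank at least three, by some form containing a hyperbolic pair.

An odd indefinite unimodular lattice of rank at least three contains a hyperbolic pair over $\ZZ$. The listed even forms visibly contain one, except for $\Theta\perp mE_8$ with $m\neq0$. For $m<0$, Lemma~\ref{lem:E8} applies. For $m>0$, we use $(-\Theta)\perp mE_8$ instead. It contains a hyperbolic pair by the same lemma, and it has the required invariants because $\Theta$ has order two in $L_4(\Lambda)$.\qed

\section{Homeomorphism classification}\label{sec:manifolds}

We first determine the definite forms of smooth manifolds, and then combine the result with Theorems~\ref{thm:forms} and~\ref{thm:HKT}.

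\subsection{Definite forms of smooth manifolds}

We need two further results, from \cite{Elk95} and \cite[Theorem~1.1]{BG18}.

\begin{theorem}\label{thm:definite-inputs}
\leavevmode
\begin{enumerate}[label=\textup{(\arabic*)}]
\item A positive definite unimodular lattice of rank $n$ other than $\ZZ^n$ has a characteristic vector of norm at most $n-8$.
\item Let $W$ be a compact smooth four-manifold with connected boundary $Y$ and negative semidefinite intersection form. Let $\mathfrak s$ be a spin$^c$ structure on $W$ whose restriction $\mathfrak t$ to $Y$ is torsion. Then
\[
c_1(\mathfrak s)^2+b_2^-(W)\leq4\underline d(Y,\mathfrak t)+2b_1(Y),
\]
where the twisted correction term $\underline d(Y,\mathfrak t)$ depends only on $(Y,\mathfrak t)$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:periodic}
Let $\lambda$ be a form of rank $n$ such that every lattice $\lambda(j)$ has an orthonormal basis. Then $\lambda\cong n\langle1\rangle$.
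\end{lemma}
\begin{proof}
Assume $n\geq1$. The Gram matrix of $\lambda$ is nonsingular on the torus $|s|=|t|=1$ and positive definite at $(1,1)$. Its eigenvalues on the torus are therefore bounded below by some $\varepsilon>0$. Let $r$ bound the absolute values of the exponents in its entries.

Let $x\in\lambda(j)$ have norm one, and regard it as a function $(\ZZ/j)^2\to\ZZ^n$. By Parseval's identity, its support has at most $1/\varepsilon$ points. The support cannot be divided into two nonempty parts at distance greater than $r$ in the maximum norm, for then $x$ would be a sum of two nonzero orthogonal vectors. So its diameter is at most $r/\varepsilon$. For large $j$, it follows that $x$ lifts to $\tilde x\in\lambda$ such that $(\tilde x,\tilde x)$ has constant term $1$.

The constant term is a positive definite integral pairing on $\lambda$. For $g\neq1$ in $\ZZ^2$, the unit vectors $g\tilde x$ and $\tilde x$ are not proportional, so they are orthogonal by the Cauchy--Schwarz inequality. This says that $(\tilde x,\tilde x)=1$, and hence $\lambda=\langle1\rangle\perp\lambda'$. Each $\lambda'(j)$ is an orthogonal summand of $\lambda(j)$, so it too has an orthonormal basis. We conclude by induction.
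\end{proof}

\begin{proposition}\label{prop:definite}
If $M$ is smooth and $\lambda_M$ is definite, then $\lambda_M\cong n\langle\pm1\rangle$.
\end{proposition}
\begin{proof}
Orient $M$ so that $\lambda_M$ is negative definite, and let $n$ be its rank. Take a regular fibre of a smooth classifying map $M\to T^2$. Join its components by tubes along arcs whose images are null-homotopic loops in $T^2$. Such arcs exist because the map is onto on fundamental groups. We obtain a connected surface $C\subset M$. For every $j$, it lifts to a surface in $M_j$ representing $F_j$, with trivial normal bundle.

Let $W_j$ be the complement of a tubular neighbourhood of this lift. Its boundary is $C\times S^1$, which is independent of $j$ and has a unique torsion spin$^c$ structure. The image of $H_2(W_j)$ in $H_2(M_j)$ is $F_j^\perp$. By \eqref{eq:homology}, the manifold $W_j$ is negative semidefinite with $b_2^-(W_j)=nj^2$.

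A characteristic class $\kappa\in H_2(M_j)$ with $\kappa\cdot F_j=0$ defines a spin$^c$ structure. Its restriction to $W_j$ is torsion on the boundary and has $c_1^2=\kappa^2$. Theorem~\ref{thm:definite-inputs}(2) gives a constant $c_M$, independent of $j$ and $\kappa$, such that
\begin{equation}\label{eq:defect}
\kappa^2+nj^2\leq c_M.
\end{equation}

Suppose that some $-\lambda_M(j)$ has no orthonormal basis. Choose $y\in H_2(M_j)$ with $y\cdot F_j=1$. The orthogonal complement of $F_j$ and $y$ is isometric to $\lambda_M(j)$. By Theorem~\ref{thm:definite-inputs}(1), it has a characteristic vector $\kappa_0$ with $\kappa_0^2+nj^2\geq8$. Then $\kappa=\kappa_0+(y\cdot y)F_j$ is characteristic in $H_2(M_j)$, is orthogonal to $F_j$, and has the same square as $\kappa_0$.

The pullback of $\kappa$ to $M_{ij}$ is characteristic and orthogonal to $F_{ij}$, and its square is $i^2\kappa^2$. Now \eqref{eq:defect} gives $8i^2\leq c_M$ for every $i$, a contradiction. Hence Lemma~\ref{lem:periodic} applies to $-\lambda_M$.
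\end{proof}

\subsection{Proof of Theorem~\ref{thm:manifolds}}

The listed quantities are homeomorphism invariants. Suppose they agree for $M$ and $M'$. If $\chi>|\sigma|$, then $\lambda_M$ and $\lambda_{M'}$ are indefinite. Their rank is at least three because $(\chi,\sigma)\neq(2,0)$, so they are isometric by Theorem~\ref{thm:forms}. If $\chi=|\sigma|$, then both manifolds are smoothable. Their forms are either zero or, by Proposition~\ref{prop:definite}, diagonal, and so are again isometric. In both cases Theorem~\ref{thm:HKT}(1) gives a homeomorphism.\qed

\begin{proof}[Proof of Corollary~\ref{cor:one}]
The signature, type, Kirby--Siebenmann invariant and Arf invariant are unchanged by stabilization, so they agree for $M$ and $M'$. If $\chi=0$, both forms vanish, and $M\cong M'$ by Theorem~\ref{thm:HKT}(1). Otherwise the once stabilized manifolds have indefinite forms of rank at least three, and Theorem~\ref{thm:manifolds} applies.

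For the last assertion, realize $9\langle1\rangle$ and $E_8\perp\langle1\rangle$ by manifolds with zero Kirby--Siebenmann invariant. They are stably homeomorphic by Theorem~\ref{thm:HKT}(3). They are not homeomorphic, because their lattices $(\lambda_M)_\ZZ$ are not isometric.
\end{proof}

\begin{remark}
The hypothesis $N_0\neq0$ enters in Lemma~\ref{lem:split}, which needs rows of length at least three, and in Steps~1 and~3 of Proposition~\ref{prop:extension}. When $N_0=0$, equation \eqref{eq:isotropic} forces $p_3$ to vanish on the finite set $Z$, so general position no longer makes $p$ unimodular. A positive answer to Question~\ref{q:two} would remove the exception $(\chi,\sigma)=(2,0)$ from Theorem~\ref{thm:manifolds}.
\end{remark}

\end{document}
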